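\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mE}{\mathcal E}
\newcommand{\mH}{\mathcal H}
\newcommand{\mB}{\mathcal B}
\newcommand{\mG}{\mathcal G}
\newcommand{\mN}{\mathcal N}
\newcommand{\mL}{\mathcal L}
\newcommand{\mM}{\mathcal M}
\newcommand{\mW}{\mathcal W}
\newcommand{\HS}{{\mathfrak S^2}}
\newcommand{\bL}{\mathbf L}
\newcommand{\bS}{\mathbf S}
\newcommand{\an}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
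\DeclareMathOperator{\Tr}{Tr}

\title{Large data scattering and resolution into equilibria\\ for systems of fermions at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we study the cubic Schr\"odinger and Hartree equations for infinitely many particles in $\R^3$, around a homogeneous state at positive temperature. In the defocusing case, we prove that every perturbation in the energy space scatters, whatever its size. This holds under an explicit bound on the density of the background and also, for fermions, for interactions of any strength whose range is large. Without these conditions, and for bounded solutions of the focusing equation around a linearly stable state, we prove that either the solution scatters or its potential splits into the potentials of finitely many stationary states. No symmetry is assumed. We interpret the scattering result in terms of random fields.
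\end{abstract}

\tableofcontents

\section{Motivations}

In this paper, we ask what becomes of an infinite gas of fermions after a perturbation of arbitrary size. The gas is described by the equation
\begin{equation}\label{eqonop}
i\partial_t\gamma=[-\Delta+w*\rho_\gamma,\gamma].
\end{equation}
The unknown is a bounded operator $\gamma\geq0$ on $L^2(\R^3)$, and $\rho_\gamma(x)=\gamma(x,x)$ is its density. The interaction $w$ is a real, even, finite measure. We write $\lambda$ for its total variation and $\hat w(\xi)=\int e^{-i\xi\cdot x}dw(x)$. The choice $w=\delta$ gives the defocusing cubic equation.

This section sets up the problem and states the results. In Section \ref{sec-WP}, we bound the solutions uniformly in time. In Section \ref{sec-crit}, we prove a scattering criterion. Sections \ref{sec-relax} and \ref{sec-nonex} show that the only obstructions to it are stationary states, and rule these out. Section \ref{sec-res} concludes the proofs, and Section \ref{sec-rf} deals with random fields.

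\subsection{Random fields and density operators}

De Suzzoni \cite{dS} observed that \eqref{eqonop} with $w=\delta$ governs the covariance of a random field $X$ solving
\begin{equation}\label{eqonrv}
i\partial_tX=-\Delta X+\E(|X|^2)X.
\end{equation}
She proved global well-posedness when $X$ is a homogeneous Gaussian field plus an arbitrary element of $L^2(\Omega,H^1(\R^3))$, and she left scattering for these solutions as an open problem. We work in the same space, written in terms of operators.

Let $H_0=-\Delta$, $D=(1-\Delta)^{1/2}$, $S(t)=e^{it\Delta}$, $S(t)_\star A=S(t)AS(-t)$ and $\tau_x\varphi=\varphi(\cdot-x)$. Inner products are antilinear on the left, and $\HS$ is the Hilbert--Schmidt class. We see the kernel of an operator $A$ as the $L^2$-valued function $x\mapsto A(x,\cdot)$, and we set
$$
(A,B)(x)=\int\overline{A(x,y)}B(x,y)\,dy,\qquad |A|=(A,A)^{1/2}.
$$
The variable $y$ plays the role of the probability variable. Bold letters $\bL^r$, $\bL^{r,s}$, $\mathbf W^{1,r}$ denote the Lebesgue, Lorentz and Sobolev spaces of $L^2$-valued functions, so that $\bL^2=\HS$. We use the Hilbert spaces $\mE$ and $\mH$ with norms
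$$
\|Z\|_{\mE}=\|DZ\|_\HS,\qquad \|Q\|_{\mH}=\|DQD\|_\HS .
$$
We also write $\rho(Q)$ for $\rho_Q$. If $\hat Q$ is the kernel of $Q$ in Fourier variables, then $\widehat{\rho(Q)}(\xi)$ is a constant times $\int\hat Q(p+\xi/2,p-\xi/2)\,dp$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{trace}
\|\rho(Q)\|_{H^{1/2}}\lesssim\|Q\|_\mH,\qquad \|\rho(Q)\|_{L^2}\lesssim\|D^{7/8}QD^{7/8}\|_\HS,\qquad \|\rho(Q)\|_{H^2}\lesssim\|D^2QD^2\|_\HS .
\end{equation}

\subsection{Equilibria}

Throughout the paper, $f\in C^\infty([0,\infty))$ is a positive function such that, for some $b>0$,
\begin{equation}\label{hypf}
-f'\geq bf,\qquad |f^{(j)}|\leq C_jf\quad\text{for all }j\geq1.
\end{equation}
This covers the Fermi--Dirac distributions $(e^{(E-\mu)/T}+1)^{-1}$, the Boltzmann distributions, and the Bose--Einstein distributions with $\mu<0$, at every temperature $T>0$. We set
$$
\gamma_f=f(H_0),\qquad g=\gamma_f^{1/2},\qquad m=\rho_{\gamma_f}=(2\pi)^{-3}\int f(|p|^2)\,dp .
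$$
The operator $\gamma_f$ is a stationary solution of \eqref{eqonop}, and $g$ is a Fourier multiplier with a Schwartz symbol. The energy space of \cite{dS} is
$$
\Sigma_f=\{(g+Z)(g+Z)^*\ :\ Z\in\mE\}\subset\gamma_f+\mH .
$$
Given a solution $\gamma$, we always write
$$
Q=\gamma-\gamma_f,\qquad n=\rho(Q),\qquad V=w*n,
$$
so that \eqref{eqonop} reads $i\partial_t\gamma=[H_0+V,\gamma]$. Implicit constants may depend on $f$ and $w$.

\begin{definition}
An \emph{equilibrium} is an operator $\gamma=\gamma_f+Q\geq0$, with $Q\in\mH$, which commutes with $H_0+W$, where $W=w*\rho(Q)$. We call $W$ its \emph{potential}. We write $\mW$ for the set of non-zero potentials of equilibria.
\end{definition}

Here $W\in L^2$, so $H_0+W$ is self-adjoint on $H^2$ and $C_c^\infty$ is a core. The linear response of $\gamma_f$ is described by
$$
\mathcal K(\sigma,\xi)=2\sin(\sigma|\xi|^2)\,G(2\sigma|\xi|),\qquad G(r)=(2\pi)^{-3}\int f(|p|^2)e^{irp_1}dp .
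$$
The usual condition of linear stability, or Penrose condition, is
\begin{equation}\label{penrose}
\inf_{\Re z\geq0,\ \xi\neq0}\Big|1+\hat w(\xi)\int_0^\infty e^{-z\sigma}\mathcal K(\sigma,\xi)\,d\sigma\Big|>0 .
\end{equation}
It holds whenever $\hat w\geq0$, see Lemma \ref{lem-penrose}.

\subsection{Earlier results on stability}

The study of \eqref{eqonop} around $\gamma_f$ starts with Lewin and Sabin. In \cite{LS1}, they proved global well-posedness for large data by means of a relative free energy. Singular interactions are treated in \cite{CHP1,dS,HH}. In \cite{LS2}, they proved scattering for small data in dimension $2$. They discuss there the problem of removing the smallness assumption, and note that their method does not cover data which are only small in relative entropy.

Scattering has since been proved in higher dimensions, for rough interactions and for random fields \cite{CHP2,CdS1,CdS2,Ha,BHS}, with decay rates \cite{Sm,You}, and with an exchange term \cite{CDSM,NY}. For $w=\delta$ in dimension $3$, the results of \cite{Ha,BHS} require $D^{1/2}Q(0)D^{1/2}$ to be small in the Schatten class $\mathfrak S^{3/2}$. The result of \cite{CdS2} requires a small random perturbation with extra decay in space. As far as we know, every published scattering result around a non-zero homogeneous state is restricted to small data. When $f=0$, large data are handled in \cite{dS} with Morawetz estimates, and we know of no such estimate at positive density.

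\subsection{Main results}

Solutions with initial datum $\gamma_0\in\Sigma_f$ are constructed in Subsection \ref{subsec-lwp}.

\begin{definition}\label{def-scat}
A solution on $[0,\infty)$ \emph{scatters} if $n\in L^2([0,\infty),\dot H^{1/2}\cap\dot H^1)$ and there exist $Z^\sharp(t)\in\mE$ and $Z_+\in\mE$ such that
$$
\gamma(t)=(g+Z^\sharp(t))(g+Z^\sharp(t))^*,\qquad \lim_{t\to+\infty}\|Z^\sharp(t)-S(t)_\star Z_+\|_\mE=0 .
$$
Scattering at $-\infty$ is defined in the same way.
\end{definition}

With $\gamma_+=(g+Z_+)(g+Z_+)^*\in\Sigma_f$, this implies
$$
\lim_{t\to+\infty}\|\gamma(t)-e^{it\Delta}\gamma_+e^{-it\Delta}\|_\mH=0 .
$$

\begin{theo}\label{th1}
Assume that $w\geq0$ and $\hat w\geq0$, and let $\gamma_0\in\Sigma_f$. Assume one of the following conditions:
\begin{itemize}
\item[(i)] $\lambda^3\,m\,f(0)^2\leq350$;
\item[(ii)] $f\leq1$, $\gamma_0\leq1$ and $w=\ell^{-3}w_1(\cdot/\ell)$, where $(1+|x|^2)w_1\in L^1$ and $\ell$ is larger than a constant $\ell_0(f,w_1)$.
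\end{itemize}
Then the solution of \eqref{eqonop} with initial datum $\gamma_0$ is global and scatters in both time directions.
\end{theo}

\begin{remark}
Neither condition limits the size of the perturbation in $\mE$. For the cubic equation and a Fermi--Dirac state, (i) holds at every positive temperature if $m\leq350$, and at any given density if the temperature is high enough. In (ii), the bound $\gamma_0\leq1$ is the Pauli principle, and the strength $\lambda=\int w_1$ is arbitrary.
\end{remark}

\begin{theo}\label{th2}
Assume \eqref{penrose}. Let $\gamma$ be a solution on $[0,\infty)$, with $\gamma_0\in\Sigma_f$, such that
\begin{equation}\label{bounded}
\sup_{t\geq0}\|Q(t)\|_\mH\leq\Lambda<\infty .
\end{equation}
If $\hat w\geq0$, these assumptions hold for every $\gamma_0\in\Sigma_f$. Then one of the following holds.
\begin{itemize}
\item[(a)] The solution scatters.
\item[(b)] Every sequence $t_k\to\infty$ has a subsequence for which there exist $1\leq J\leq J_0(f,w,\Lambda)$, potentials $W^1,\dots,W^J\in\mW$ and points $x_k^j$, with $|x_k^i-x_k^j|\to\infty$ for $i\neq j$, such that
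\begin{equation}\label{resolution}
\lim_{k\to\infty}\Big\|V(t_k+t)-\sum_{j=1}^JW^j(\cdot-x_k^j)\Big\|_{L^p}=0\qquad\text{for all }t\in\R,\ 2<p<3 .
\end{equation}
\end{itemize}
Moreover, (a) holds if $\Lambda$ is small. In particular, it holds if $\hat w\geq0$ and $\gamma_0=(g+Z_0)(g+Z_0)^*$ with $\|Z_0\|_\mE$ small.
\end{theo}

\begin{remark}
Theorem \ref{th2} is a soliton resolution for the potential, in which all solitons are at rest. It does not describe the remainder in the energy norm. Case (b) occurs for $w=-\delta$, see Proposition \ref{prop-foc}. We do not know whether it can occur for $w=\delta$ when (i) fails. Zero temperature is not covered.
\end{remark}

The proof uses the background as a probe. By \eqref{bounded}, the scattering operator of the potential $V(t)$ commutes with $\gamma_f$ up to a compact error, and this error disappears as $t\to\infty$. Since $f$ is injective, the limit commutes with $H_0$. Testing it on fast particles shows that all limits of $V$ are independent of time. A Lieb--Thirring inequality then shows that they vanish. Finally, to pass from the decay of $V$ to scattering, we prove that the nonlinear part of the density lies in $L^2_{t,x}$, although the linear part is only controlled in $L^2_t\dot H^{1/2}$ at low frequencies.

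Several ideas come from elsewhere. The scheme of showing that limits of a solution do not radiate, and then classifying them, is that of \cite{Tao,DKM}. Recovering a potential from the high velocity limit of a scattering operator is the method of Enss and Weder \cite{EW,We}. Our conserved quantity is a form of the relative free energy of \cite{LS1}. The treatment of the linear response follows \cite{LS2}, and the space $L^2_t\dot H^{1/2}$ for densities comes from \cite{CHP1,CHP2}.

\section{Well-posedness and bounds uniform in time}\label{sec-WP}

In this section, we construct the solutions and prove \eqref{bounded} when $\hat w\geq0$.

\subsection{Local well-posedness}\label{subsec-lwp}

The local theory is essentially that of \cite{dS}. Let $Y(t)=S(t)g$. Then $|Y|^2=m$ and $|\nabla Y|$ is a constant. We look for $\gamma=AA^*$ with $A=Y+Z$ and
\begin{equation}\label{eqonZ}
i\partial_tZ=H_0Z+V(Y+Z),\qquad V=w*n,\qquad n=2\Re(Y,Z)+|Z|^2,\qquad Z(0)=Z_0 .
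\end{equation}

\begin{proposition}\label{prop-lwp}
For $Z_0\in\mE$, the equation \eqref{eqonZ} has a unique maximal solution in $C(I,\mE)\cap L^{8/3}_{\rm loc}(I,\mathbf W^{1,4})$. It is global unless $\|Z(t)\|_\mE$ blows up in finite time. Moreover, $n$ and $V$ belong to $L^{8/3}_{\rm loc}(I,H^1)\cap L^{4/3}_{\rm loc}(I,L^\infty)$.
\end{proposition}

\begin{proof}
The Strichartz estimates \cite{KeT} extend to $L^2$-valued functions by Minkowski's inequality. The pair $(8/3,4)$ is admissible and $\mathbf W^{1,4}\subset\bL^\infty$. With $z=1+\|Z\|_{\bL^\infty}$, the Leibniz rule gives
$$
\|n\|_{L^\infty}\lesssim z^2,\qquad\|n\|_{H^1}\lesssim z\|Z\|_\mE,\qquad\|V(Y+Z)\|_\mE\lesssim z\|V\|_{H^1}+\|V\|_{L^\infty}\|Z\|_\mE\lesssim z^2\|Z\|_\mE .
$$
These bounds are multilinear, so they also apply to differences. As $z^2$ is controlled in $L^{4/3}_t$, integration over a time $T\leq1$ gains a factor $T^{1/4}$. The Duhamel map is therefore a contraction for a time depending only on the $\mE$ norm of the datum.
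\end{proof}

The same estimates solve the linear equation with this $V$ fixed and a source in $L^1_{\rm loc}(I,\mE)$. Since $V\in L^1_{\rm loc}(I,L^\infty)$, the operators $H_0+V(t)$ generate a unitary propagator $U(t,s)$ on $L^2$. With $U(t)=U(t,0)$, we have
$$
A(t)=U(t)(g+Z_0),\qquad\gamma(t)=U(t)\gamma_0U(t)^* .
$$
We call $\gamma$ the solution with initial datum $\gamma_0=(g+Z_0)(g+Z_0)^*$. If $Z_0'$ gives the same $\gamma_0$, then $U(t)(g+Z_0')-Y(t)$ has the same density $n$ and so solves \eqref{eqonZ}. Hence $\gamma$ depends only on $\gamma_0$.

\subsection{Global bounds in the defocusing case}

\begin{proposition}\label{prop-gwp}
Assume that $\hat w\geq0$. Then the solution is global and
$$
\sup_{t\in\R}\|Q(t)\|_\mH\lesssim\mathcal F^{1/2}+\mathcal F,\qquad\text{where }\ \mathcal F=\|Z_0\|_\mE^2+\int V(0)n(0)\,dx .
$$
\end{proposition}

We need two lemmas. Set $\Theta(t)=U(t)-S(t)$. If $h$ is a Fourier multiplier with a real Schwartz symbol, then
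\begin{equation}\label{eqonTheta}
i\partial_t(\Theta h)=(H_0+V)\Theta h+VS(t)h,\qquad\Theta(0)h=0 .
\end{equation}
Hence $\Theta h\in C(I,\mE)$ and $\|\Theta(t)h\|_\HS\leq C_h|\int_0^t\|V\|_{L^2}|$. The operator $S(-t)\Theta(t)$ is a unitary operator minus the identity, so it is normal. It follows that, for every bounded real Fourier multiplier $h$,
\begin{equation}\label{normal}
\|h\Theta\|_\HS=\|\Theta h\|_\HS .
\end{equation}
We write $Z=P+R$ with $P=\Theta g$ and $R=UZ_0$, and we define
$$
\mG(t)=\|\nabla Z\|_\HS^2-\an{PH_0,P}_\HS-2\Re\an{PH_0,R}_\HS .
$$

\begin{lemma}\label{lem-cons}
The quantity $\mG+\frac12\int Vn\,dx$ does not depend on time.
\end{lemma}

\begin{proof}
Since $VA\in L^1_{\rm loc}(I,\mE)$, we have $\partial_t\|\nabla Z\|_\HS^2=2\Im\an{\nabla Z,\nabla(VA)}_\HS$. We use \eqref{eqonTheta} with $h=g$ and $h=gH_0$, together with $i\partial_tR=(H_0+V)R$. The terms containing $H_0+V$ cancel by unitarity. As $YH_0=-\Delta Y$, we get
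$$
\partial_t\big(\an{PH_0,P}_\HS+2\Re\an{PH_0,R}_\HS\big)=2\Im\an{P+R,VYH_0}_\HS=-2\Im\int(\nabla Y,\nabla(VZ))\,dx .
$$
The function $(\nabla Z,\nabla A)+(\nabla Y,\nabla Z)$ is real, so only the terms containing $\nabla V$ remain:
$$
\partial_t\mG=-\int\nabla V\cdot\jmath\,dx,\qquad \jmath=2\Im\big((A,\nabla Z)+(Z,\nabla Y)\big)\in L^{8/3}_{\rm loc}(I,L^2).
$$
On the other hand, $\jmath$ differs from $2\Im(A,\nabla A)$ by a constant, and the equation gives $\partial_tn=-\operatorname{div}\jmath$. Thus $n\in L^2_{\rm loc}H^1$ and $\partial_tn\in L^2_{\rm loc}H^{-1}$. Since $w$ is even, $\partial_t\frac12\int Vn=\an{V,\partial_tn}=\int\nabla V\cdot\jmath$.
\end{proof}

\begin{lemma}\label{lem-coer}
Let $L=2/b$ and $\mG_1=\mG+(2L+1)\|Z_0\|_\HS^2$. Then $\mG_1\geq0$ and $\|Q\|_\mH\lesssim\mG_1^{1/2}+\mG_1$.
\end{lemma}

\begin{proof}
Let $a(p,p')$ and $r(p,p')$ be the kernels of $P$ and $R$ in Fourier variables. Set $E=|p|^2$, $E'=|p'|^2$, $s=E-E'$ and $u=a/\sqrt{f(E')}$. Then $\Theta h$ and $h\Theta$ have kernels $u\,h(p')$ and $h(p)\,u$. Since $\|R\|_\HS=\|Z_0\|_\HS$,
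$$
\mG_1=\iint s|a|^2+2s\Re(\bar ar)+(E+2L+1)|r|^2 .
$$
Let $\Phi(E)=\int_E^\infty f\leq f(E)/b$. By \eqref{normal} with $h=\Phi(H_0)^{1/2}$, the integrals of $\Phi(E)|u|^2$ and $\Phi(E')|u|^2$ are finite and equal. Adding their difference gives $\mG_1=\iint e$, where
$$
e=d|a|^2+2s\Re(\bar ar)+(E+2L+1)|r|^2,\qquad d=\int_{E'}^E\Big(1-\frac{f(\mu)}{f(E')}\Big)d\mu .
$$
By \eqref{hypf}, $d\geq s-(1-e^{-bs})/b$. If $s\geq0$, this gives $d\geq s^2/(s+L)$, because $x-2+(x+2)e^{-x}\geq0$ for $x\geq0$. If $s\leq0$, it gives $d\geq s^2/L$. With $\vartheta=s/(s+L)$, we obtain
\begin{equation}\label{elower}
e\geq\begin{cases}(s+L)|r+\vartheta a|^2+(1+E')|r|^2&\text{if }s\geq0,\\[2pt] \frac d2|a|^2+(1+E)|r|^2&\text{if }s\leq0.\end{cases}
\end{equation}

We compare $A$ with $B=D^{-2}UD^2g$. The operator $DB$ is bounded uniformly in time, and $A-B$ has kernel $r+sa/(1+E)$. For $s\geq0$, we write
$$
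r+\frac{sa}{1+E}=\frac{s+L}{1+E}(r+\vartheta a)+\frac{1+E'-L}{1+E}\,r ,
$$
and for $s\leq0$ we use $s^2\leq Ld$. In both cases, \eqref{elower} gives $(1+E)|r+sa/(1+E)|^2\lesssim e$. Hence $\|A-B\|_\mE^2\lesssim\mG_1$.

Next, let $\tilde f(E)=(1+E)^2f(E)$. Then $BB^*-\gamma_f=D^{-2}[\Theta,\tilde f(H_0)]U^*D^{-2}$, so that
$$
\|BB^*-\gamma_f\|_\mH^2\leq\iint|\tilde f(E)-\tilde f(E')|^2|u|^2\lesssim\iint\min(1,s^2)\,f(\min(E,E'))\,|u|^2 .
$$
We used $|\tilde f|+|\tilde f'|\lesssim\sqrt f$. For $s\geq0$, the last integrand is $\lesssim\vartheta^2|a|^2\lesssim e$. For $s\leq0$, it is $\lesssim d|a|^2\lesssim e$, because by \eqref{hypf}
$$
d\,f(E')=\int_E^{E'}(\mu-E)(-f'(\mu))\,d\mu\gtrsim\min(1,s^2)f(E).
$$
We conclude by writing $Q=(BB^*-\gamma_f)+B(A-B)^*+(A-B)B^*+(A-B)(A-B)^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-gwp}]
As $\int Vn\geq0$, Lemma \ref{lem-cons} gives $\mG_1\lesssim\mathcal F$ on $I$, and Lemma \ref{lem-coer} gives the bound on $Q$. By \eqref{trace}, $V$ is bounded in $L^2$, so $\|P\|_\HS+\|PH_0\|_\HS=O(|t|)$. The definition of $\mG$ now yields $\|Z(t)\|_\mE=O(1+|t|)$, and $I=\R$.
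\end{proof}

\section{A scattering criterion}\label{sec-crit}

In this section, we show that a bounded solution scatters as soon as its potential is eventually small in $L^{5/2}$.

\begin{proposition}\label{prop-crit}
Assume \eqref{penrose}. For every $\Lambda>0$, there exists $\varepsilon=\varepsilon(\Lambda)>0$ such that:
\begin{itemize}
\item[(1)] a solution satisfying \eqref{bounded} and $\limsup_{t\to\infty}\|V(t)\|_{L^{5/2}}\leq\varepsilon$ scatters;
\item[(2)] an equilibrium satisfying $\|Q\|_\mH\leq\Lambda$ and $\|W\|_{L^{5/2}}\leq\varepsilon$ has $W=0$.
\end{itemize}
\end{proposition}

\subsection{Linear estimates}

The first lemma is a variant of the estimates of \cite{CHP1,CHP2}.

\begin{lemma}\label{lem-free}
For every interval $I$,
$$
\|\rho(S(t)_\star Q)\|_{L^2(\R,\dot H^{1/2}\cap\dot H^1)}\lesssim\|Q\|_\mH,\qquad\Big\|\int_IS(-t)_\star[V(t),g]\,dt\Big\|_\mE\lesssim\|V\|_{L^2(I,\dot H^{1/2})} .
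$$
\end{lemma}

\begin{proof}
Let $p_\pm=p\pm\xi/2$. The Fourier transform of $\rho(S(t)_\star Q)$ is a constant times $\int e^{-2it\xi\cdot p}\hat Q(p_+,p_-)\,dp$. On any plane orthogonal to $\xi$, the integral of $\an{p_+}^{-2}\an{p_-}^{-2}$ is
$$
\lesssim\int_{\R^2}\an y^{-2}\big(\an\xi^2+|y|^2\big)^{-1}dy\lesssim\an\xi^{-1}.
$$
By Plancherel's theorem in $t$ and the Cauchy--Schwarz inequality on these planes,
$$
\int_\R|\widehat{\rho(S(t)_\star Q)}(\xi)|^2dt\lesssim|\xi|^{-1}\an\xi^{-1}\int\an{p_+}^2\an{p_-}^2|\hat Q(p_+,p_-)|^2dp .
$$
This gives the first estimate.

The kernel of the second operator at $(p_+,p_-)$ is a constant times $(g(p_-)-g(p_+))\tilde V(2\xi\cdot p,\xi)$, where $\tilde V(\omega,\xi)=\int_Ie^{i\omega t}\hat V(t,\xi)\,dt$. On any plane orthogonal to $\xi$, the integral of $\an{p_+}^2|g(p_-)-g(p_+)|^2$ is $\lesssim|\xi|^2$. This follows from the mean value theorem if $|\xi|\leq1$, and from $\an{p_+}\lesssim\an\xi\an{p_-}$ otherwise. The squared norm is thus $\lesssim\iint|\xi|\,|\tilde V(\omega,\xi)|^2d\omega\,d\xi$.
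\end{proof}

On an interval $I=[T,T']$, we set
$$
\mL n(t)=i\int_T^t\rho\big(S(t-s)_\star[w*n(s),\gamma_f]\big)ds .
$$
Since $(2\pi)^{-3}\int e^{-2i\sigma\xi\cdot p}(f(|p_-|^2)-f(|p_+|^2))\,dp=-i\mathcal K(\sigma,\xi)$, we have
$$
\widehat{\mL n}(t,\xi)=\hat w(\xi)\int_T^t\mathcal K(t-s,\xi)\,\hat n(s,\xi)\,ds .
$$

\begin{lemma}\label{lem-penrose}
Under \eqref{penrose}, the operator $1+\mL$ is invertible on $L^2(I,\dot H^\alpha)$ for $0\leq\alpha\leq1$, with a bound independent of $I$. The condition \eqref{penrose} holds if $\hat w\geq0$, or if $\lambda\int_0^\infty r|G(r)|\,dr<2$.
\end{lemma}

\begin{proof}
With $\kappa=|\xi|$ and $\zeta=z/(2\kappa)$, the integral in \eqref{penrose} is
$$
\mM(\zeta,\kappa)=\int_0^\infty e^{-\zeta r}\,\frac{\sin(\kappa r/2)}{\kappa}\,G(r)\,dr,\qquad|\mM|\leq\frac12\int_0^\infty r|G(r)|\,dr .
$$
For fixed $\xi$, the equation $(1+\mL)n=v$ is a Volterra equation. Its unique solution is obtained by extending $v$ by $0$ and dividing its Laplace transform by $1+\hat w\mM$. The first claim follows from the Paley--Wiener and Plancherel theorems. The last one follows from the bound on $|\mM|$.

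Assume now that $\hat w\geq0$. The function $\mM$ extends continuously to $\{\Re\zeta\geq0,\ \kappa\geq0\}$, and it tends to $0$ at infinity. By compactness, it is enough to show that it takes no negative real value on this set. We have $G(r)=\int_\R\phi(v)e^{ivr}dv$, where $\phi(v)=(8\pi^2)^{-1}\int_{v^2}^\infty f$. Therefore
$$
\frac{\sin(\kappa r/2)}\kappa G(r)=\int_0^\infty\beta_\kappa(v)\sin(vr)\,dv,\qquad\beta_\kappa(v)=\frac{\phi(v-\kappa/2)-\phi(v+\kappa/2)}\kappa,\qquad\beta_0=-\phi' .
$$
The function $\beta_\kappa$ is odd, and positive on $(0,\infty)$. For $\Re\zeta>0$, we get $\mM=\int_0^\infty v\beta_\kappa(v)(\zeta^2+v^2)^{-1}dv$. This is positive if $\zeta$ is real, and it is not real otherwise. By continuity, $\mM(0,\kappa)\geq0$. Finally, $\Im\mM(iy,\kappa)=-\frac\pi2\beta_\kappa(y)\neq0$ for real $y\neq0$.
\end{proof}

\subsection{An endpoint estimate for the nonlinear density}

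Let $\mB=\bL^{6/5,1}$. We recall from \cite{BL,ON} that $(L^1,L^{4/3})_{2/3,1}=L^{6/5,1}$, that $L^{3,2}\cdot L^2\subset L^{6/5,1}$, and that $\dot H^{1/2}\subset L^{3,2}$. These facts extend to $L^2$-valued functions by taking pointwise norms.

\begin{lemma}\label{lem-end}
Let $a$ be a Fourier multiplier with $|\partial^\alpha a(\xi)|\leq\an\xi^{-7/8-|\alpha|}$ for $|\alpha|\leq4$. Let $\mathcal T_\sigma F$ denote either $\rho(S(\sigma)_\star(aF))$ or $\rho(S(\sigma)_\star(Fa))$. Then, for $\sigma>0$,
\begin{equation}\label{disp}
\|\mathcal T_\sigma F\|_{L^2}\lesssim\sigma^{-3/2}\|F\|_{\bL^1},\qquad\|\mathcal T_\sigma F\|_{L^2}\lesssim\sigma^{-3/4}\|F\|_{\bL^{4/3}},
\end{equation}
and, uniformly in $I=[T,T']$,
\begin{equation}\label{endpoint}
\Big\|\int_T^t\mathcal T_{t-s}F(s)\,ds\Big\|_{L^2(I,L^2)}\lesssim\|F\|_{L^2(I,\mB)} .
\end{equation}
\end{lemma}

\begin{proof}
If $S_\sigma$ is the convolution kernel of $S(\sigma)$, then
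$$
\rho(S(\sigma)_\star F)(z)=\int S_\sigma(z-x)\,\big[S(-\sigma)F(x,\cdot)\big](z)\,dx .
$$
By Minkowski's inequality, $\|\rho(S(\sigma)_\star F)\|_{L^2}\leq(4\pi\sigma)^{-3/2}\|F\|_{\bL^1}$.

We split $a=\sum_{j\geq0}a_j$ into dyadic pieces. The convolution kernel of $a_j$ has norm $\lesssim2^{-7j/8}$ in $L^1$ and $\lesssim2^{5j/8}$ in $L^2$. The corresponding piece of $\mathcal T_\sigma$ thus has norm $\lesssim2^{-7j/8}\sigma^{-3/2}$ from $\bL^1$ to $L^2$. By the Cauchy--Schwarz inequality, it has norm $\lesssim2^{5j/8}$ from $\bL^2$ to $L^2$. By interpolation, it has norm $\lesssim2^{-j/8}\sigma^{-3/4}$ from $\bL^{4/3}$ to $L^2$. Summing over $j$ gives \eqref{disp}.

It follows that $\|\mathcal T_\sigma F\|_{L^2}\lesssim\omega(\sigma,F)$, where
$$
\omega(\sigma,F)=\sigma^{-3/2}\inf_{F=F_1+F_2}\big(\|F_1\|_{\bL^1}+\sigma^{3/4}\|F_2\|_{\bL^{4/3}}\big).
$$
The change of variable $\sigma\mapsto\sigma^{3/4}$ shows that $\int_0^\infty\omega(\sigma,F)\,d\sigma$ is a constant times the norm of $F$ in $(\bL^1,\bL^{4/3})_{2/3,1}=\mB$. Let $0\leq\psi\in L^2(\R)$, and let $\psi^*$ be its Hardy--Littlewood maximal function. As $\omega$ is non-increasing in $\sigma$,
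$$
\int_I\int_0^\infty\omega(\sigma,F(s))\,\psi(s+\sigma)\,d\sigma\,ds\lesssim\int_I\|F(s)\|_\mB\,\psi^*(s)\,ds\lesssim\|F\|_{L^2(I,\mB)}\|\psi\|_{L^2}.
$$
This is \eqref{endpoint} by duality.
\end{proof}

\subsection{From a small potential to scattering}

In this subsection, $\gamma$ is either a solution satisfying \eqref{bounded}, or an equilibrium with $\|Q\|_\mH\leq\Lambda$. In the second case, $V(t)=W$ and $U(t,s)=e^{-i(t-s)(H_0+W)}$. For a Schwartz function $\varphi$ and $\sigma_0\geq-t$, Duhamel's formula gives
\begin{equation}\label{cook}
U(t,t+\sigma_0)S(\sigma_0)\varphi=\varphi+i\int_0^{\sigma_0}U(t,t+\sigma)V(t+\sigma)S(\sigma)\varphi\,d\sigma .
\end{equation}
We set $\Omega_-(t)=U(t)S(-t)$ and $q(t)=Q(t)D^{7/8}$.

\begin{lemma}\label{lem-small}
For all $\eta,\Lambda>0$, there exists $\varepsilon>0$ such that $\limsup_{t\to\infty}\|V(t)\|_{L^{5/2}}\leq\varepsilon$ implies $\limsup_{t\to\infty}\|q(t)\|_{\bL^{3,2}}<\eta$.
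\end{lemma}

\begin{proof}
Let $\varphi$ be a Schwartz function. As $\|S(\sigma)\varphi\|_{L^{10}}\leq C_\varphi\an\sigma^{-6/5}$, the formula \eqref{cook} with $\sigma_0=-t$ gives
$$
\limsup_{t\to\infty}\ \sup_x\|(\Omega_-(t)-1)\tau_x\varphi\|_{L^2}\leq C_\varphi\,\varepsilon .
$$
From $\gamma(t)=U(t)\gamma(0)U(t)^*$, we get
$$
Q(t)=U(t)Q(0)S(-t)-\gamma(t)(\Omega_-(t)-1)+(\Omega_-(t)-1)\gamma_f .
$$
The operator $Q(0)$ is compact, and $S(-t)\tau_x\varphi$ tends weakly to $0$, uniformly in $x$. Hence
$$
\limsup_{t\to\infty}\ \sup_x\|Q(t)\tau_x\varphi\|_{L^2}\leq C_\varphi(1+\Lambda)\varepsilon .
$$
We take for $\varphi$ the convolution kernel of $h=e^{\nu\Delta}$. Since $Q$ is self-adjoint, $|hQ|(x)=\|Q\tau_x\varphi\|_{L^2}$. Thus $\limsup\|hqh\|_{\bL^\infty}\leq C_\nu(1+\Lambda)\varepsilon$. Besides,
$$
\|hqh\|_{\bL^{3,2}}\lesssim\Lambda^{2/3}\|hqh\|_{\bL^\infty}^{1/3},\qquad\|q-hqh\|_{\bL^{3,2}}\lesssim\|D^{1/2}(Q-hQh)D^{7/8}\|_\HS\lesssim\nu^{1/16}\Lambda .
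$$
We choose $\nu$ small, and then $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-crit}]
Let $\eta>0$ be a small constant, depending only on $f$ and $w$, and let $\varepsilon$ be given by Lemma \ref{lem-small}. We fix $T$ such that $\|q(t)\|_{\bL^{3,2}}\leq\eta$ for $t\geq T$. In the first two steps, space-time norms are taken on $I=[T,T']$, and the constants do not depend on $T'$.

\emph{Step 1: the density in $L^2$.} Taking the density in Duhamel's formula for $Q$ gives
$$
(1+\mL)n=\rho(S(t-T)_\star Q(T))+\mN,\qquad\mN(t)=2\Im\int_T^t\rho\big(S(t-s)_\star(VQ)(s)\big)ds .
$$
To justify this, we multiply the formula on both sides by $e^{\nu\Delta}$ and let $\nu\to0$. We can pass to the limit by \eqref{disp}, because $VQ=(Vq)D^{-7/8}$ and $Vq$ is bounded in $\bL^{4/3}$.

We write $n=n_1+n_2$ with $n_2=(1+\mL)^{-1}\mN$. By \eqref{trace} and Lemma \ref{lem-penrose}, both terms are in $L^2(I,L^2)$. By Lemmas \ref{lem-free} and \ref{lem-penrose},
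$$
\|n_1\|_{L^2(\dot H^{1/2}\cap\dot H^1)}\lesssim\Lambda .
$$
H\"older's inequality in Lorentz spaces gives
$$
\|Vq\|_\mB\lesssim\|w*n_1\|_{L^{3,2}}\|q\|_{\bL^2}+\|w*n_2\|_{L^2}\|q\|_{\bL^{3,2}}\lesssim\Lambda\|n_1\|_{\dot H^{1/2}}+\eta\|n_2\|_{L^2}.
$$
By \eqref{endpoint}, $\|n_2\|_{L^2L^2}\lesssim\Lambda^2+\eta\|n_2\|_{L^2L^2}$. For $\eta$ small, we obtain
\begin{equation}\label{n2}
\|n_2\|_{L^2L^2}\lesssim\Lambda^2 .
\end{equation}
Hence $n\in L^2([T,\infty),L^3+L^2)$. For an equilibrium, $n$ does not depend on time, so $n=0$. This proves (2).

\emph{Step 2: the gradient of the density.} From now on, $\gamma$ is a solution. By Proposition \ref{prop-lwp}, $\nabla n_2\in L^2(I,L^2)$. We use $\partial_j\rho(F)=\rho(\partial_jF)-\rho(F\partial_j)$ with $F=VQ$. The first term is $\partial_jVQ=(\partial_j(Vq))D^{-7/8}$, and
$$
\|\nabla(Vq)\|_\mB\lesssim\eta\|\nabla V\|_{L^2}+\Lambda\|V\|_{\dot H^{1/2}} .
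$$
For the second term, set $F_j=VQ\partial_j$. Since $\|Q\partial_j\|_\mE\leq\Lambda$,
$$
\|F_j\|_\mB\lesssim\Lambda\|V\|_{\dot H^{1/2}},\qquad\|\nabla F_j\|_\mB\lesssim\Lambda\|\nabla V\|_{L^2}+\Lambda\|V\|_{\dot H^{1/2}} .
$$
For $\mu\geq1$, we write
$$
F_j=\mu^2(\mu^2-\Delta)^{-1}F_j-\sum_l(\mu^2-\Delta)^{-1}\partial_l\,(\partial_lF_j).
$$
The multipliers $\mu^2(\mu^2-\Delta)^{-1}$ and $(\mu^2-\Delta)^{-1}\partial_l$ satisfy the assumption of Lemma \ref{lem-end} up to factors $C_\mu$ and $C\mu^{-1/8}$ respectively. Therefore
$$
\|\nabla n_2\|_{L^2L^2}\lesssim(\eta+\Lambda\mu^{-1/8})\|\nabla n\|_{L^2L^2}+C_\mu\Lambda\|n\|_{L^2\dot H^{1/2}} .
$$
We choose $\mu$ such that $\Lambda\mu^{-1/8}\leq\eta$. By \eqref{n2} and interpolation, the number $y=\|\nabla n_2\|_{L^2L^2}$ satisfies
$$
y\lesssim\eta(\Lambda+y)+C_\mu\Lambda^2(1+y^{1/2}).
$$
For $\eta$ small, $y$ is bounded independently of $T'$. With Proposition \ref{prop-lwp} on $[0,T]$, we conclude that $n$ and $V$ belong to $L^2([0,\infty),\dot H^{1/2}\cap\dot H^1)$.

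\emph{Step 3: convergence.} Let
$$
Z^\sharp=U(g+Z_0)U^*-g=(Z-g\Theta)U^* .
$$
Then $\gamma=(g+Z^\sharp)(g+Z^\sharp)^*$. By \eqref{normal}, $Z^\sharp$ is locally bounded in $\mE$. It solves
$$
i\partial_tZ^\sharp=[H_0,Z^\sharp]+[V,g]+VZ^\sharp-Z^\sharp V .
$$
Multiplication on the right by $S(t)$ preserves $|F|$. Hence the dual endpoint Strichartz estimate \cite{KeT} gives $\|\int_IS(-t)_\star F\,dt\|_\HS\lesssim\|F\|_{L^2(I,\bL^{6/5})}$. We apply it to $VZ^\sharp$, to $\nabla(VZ^\sharp)$, and to the adjoint of $DZ^\sharp V$, using
$$
\|VZ^\sharp\|_{\mathbf W^{1,6/5}}+\|V(DZ^\sharp)^*\|_{\bL^{6/5}}\lesssim\big(\|V\|_{L^3}+\|\nabla V\|_{L^2}\big)\|Z^\sharp\|_\mE .
$$
Together with Lemma \ref{lem-free}, this gives, for $t_1<t_2$,
$$
\|S(-t_2)_\star Z^\sharp(t_2)-S(-t_1)_\star Z^\sharp(t_1)\|_\mE\lesssim\|V\|_{L^2([t_1,t_2],\dot H^{1/2}\cap\dot H^1)}\Big(1+\sup_{[t_1,t_2]}\|Z^\sharp\|_\mE\Big).
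$$
Taking $t_1$ large shows first that $Z^\sharp$ is bounded in $\mE$, and then that $S(-t)_\star Z^\sharp(t)$ converges in $\mE$. This proves (1).
\end{proof}

\section{Relaxation of the potential}\label{sec-relax}

In this section, we identify the limits of the potential of a bounded solution. We need no sign, smallness or stability assumption on $w$.

\begin{proposition}\label{prop-relax}
Let $\gamma$ be a solution satisfying \eqref{bounded}, let $t_k\to\infty$ and let $x_k\in\R^3$. There exist a subsequence and an equilibrium $\gamma_*$, with potential $W$, such that
$$
V(t_k+t,\cdot+x_k)\rightharpoonup W\quad\text{in }H^{1/2},\text{ for every }t\in\R .
$$
Moreover, $\|\gamma_*-\gamma_f\|_\mH\leq\Lambda$ and $\|\gamma_*\|\leq\|\gamma_0\|$ in operator norm.
\end{proposition}

\subsection{Limits of the scattering operator}

We first extract limits. By \eqref{trace}, $V$ is bounded in $H^{1/2}\subset L^2\cap L^3$. Hence $D^{-1}V$ is bounded in operator norm and $V\gamma_f$ is bounded in $\HS$. The equation then shows that $D^{-1}(\partial_tQ)D^{-1}$ is bounded in $\HS$. By interpolation with \eqref{bounded} and by \eqref{trace}, $V$ is uniformly continuous with values in $L^2$.

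Set $Q_k(t)=\tau_{x_k}^*Q(t_k+t)\tau_{x_k}$ and $V_k(t)=V(t_k+t,\cdot+x_k)$. By the Arzel\`a--Ascoli theorem, along a subsequence and for every $t\in\R$,
$$
Q_k(t)\rightharpoonup Q_\infty(t)\ \text{ in }\mH,\qquad V_k(t)\rightharpoonup V_\infty(t)=w*\rho(Q_\infty(t))\ \text{ in }H^{1/2}.
$$
The function $V_\infty$ is bounded and continuous with values in $L^2$. By Rellich's theorem,
\begin{equation}\label{strong}
V_k(t)\varphi\to V_\infty(t)\varphi\quad\text{in }L^2,\text{ for every Schwartz function }\varphi .
\end{equation}
For such $\varphi$, we have $\|S(\sigma)\varphi\|_{L^\infty}\leq C_\varphi\an\sigma^{-3/2}$, so we may define
$$
B_t(\varphi)=\int_\R\an{S(\sigma)\varphi,V_\infty(t+\sigma)S(\sigma)\varphi}\,d\sigma,\qquad I_t(\varphi)=\int_\R\|V_\infty(t+\sigma)S(\sigma)\varphi\|_{L^2}\,d\sigma .
$$

\begin{lemma}\label{lem-born}
For every $t\in\R$ and every Schwartz function $\varphi$,
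$$
|B_t(\varphi)-B_0(\varphi)|\leq I_t(\varphi)^2+I_0(\varphi)^2 .
$$
\end{lemma}

\begin{proof}
As $V$ is bounded in $L^2$, the integral in \eqref{cook} converges absolutely as $\sigma_0\to\infty$. This is Cook's argument \cite{RS}, and it shows that the strong limit
$$
\Omega_+(t)=\lim_{\sigma\to\infty}U(t,t+\sigma)S(\sigma)
$$
exists and is an isometry. We have $\Omega_\pm(t)=U(t)\Omega_\pm(0)S(-t)$. The scattering operator $\bS(t)=\Omega_+(t)^*\Omega_-(t)$ is thus a contraction, and
$$
\bS(t)=S(t)_\star\bS(0),\qquad\bS(0)=\Omega_+(0)^* .
$$

The operator $\gamma_0\Omega_+(0)-\Omega_+(0)\gamma_f$ is the strong limit of $U(\sigma)^*Q(\sigma)S(\sigma)$. By \eqref{bounded} and Fatou's lemma, it is Hilbert--Schmidt. So is $\gamma_0-\gamma_f$, and therefore $[\gamma_f,\bS(0)]$ is compact.

Let $\bS_\infty$ be a weak limit of $\tau_{x_k}^*\bS(t_k)\tau_{x_k}$ along a further subsequence. Since $S(-t_k)\tau_{x_k}$ tends weakly to $0$ and commutes with $\gamma_f$, we get $[\gamma_f,\bS_\infty]=0$. As $f$ is injective, $S(t)$ is a bounded Borel function of $\gamma_f$, so it commutes with $\bS_\infty$. Consequently,
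\begin{equation}\label{samelimit}
\tau_{x_k}^*\bS(t_k+t)\tau_{x_k}\rightharpoonup S(t)_\star\bS_\infty=\bS_\infty\qquad\text{for every }t\in\R .
\end{equation}

We now compare $\bS(t)$ with its Born approximation. We have $\bS-1=\Omega_+^*(\Omega_--\Omega_+)$ and $U(t+\sigma,t)\Omega_+(t)=\Omega_+(t+\sigma)S(\sigma)$. By \eqref{cook},
$$
\an{\varphi,(\bS(t)-1)\varphi}=-i\int_{-t}^\infty\an{\Omega_+(t+\sigma)S(\sigma)\varphi,V(t+\sigma)S(\sigma)\varphi}\,d\sigma
$$
and
$$
\|(\Omega_+(t+\sigma)-1)S(\sigma)\varphi\|_{L^2}\leq\int_\sigma^\infty\|V(t+\sigma')S(\sigma')\varphi\|_{L^2}\,d\sigma' .
$$
Hence
$$
\Big|\an{\varphi,(\bS(t)-1)\varphi}+i\int_{-t}^\infty\an{S(\sigma)\varphi,V(t+\sigma)S(\sigma)\varphi}\,d\sigma\Big|\leq\Big(\int_{-t}^\infty\|V(t+\sigma)S(\sigma)\varphi\|_{L^2}\,d\sigma\Big)^2 .
$$
We replace $t$ by $t_k+t$ and $\varphi$ by $\tau_{x_k}\varphi$. By \eqref{strong}, \eqref{samelimit} and dominated convergence,
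$$
|\an{\varphi,(\bS_\infty-1)\varphi}+iB_t(\varphi)|\leq I_t(\varphi)^2 .
$$
The first term does not depend on $t$, and the lemma follows.
\end{proof}

\subsection{The high velocity limit}

We only know that $V_\infty$ is in $L^2$, so we average over the velocities instead of following a single direction.

\begin{lemma}\label{lem-static}
The potential $V_\infty$ does not depend on time.
\end{lemma}

\begin{proof}
We fix a Schwartz function $\varphi$ and let the constants depend on $\varphi$ and $\Lambda$. Let $\varphi_v=e^{iv\cdot x/2}\varphi$, so that $|S(\sigma)\varphi_v|(x)=|S(\sigma)\varphi|(x-\sigma v)$. Let $\chi$ be the standard Gaussian density on $\R^3$. For real $y\neq0$,
$$
\int\chi(v)|V_\infty(t,x+yv)|^2dv\lesssim|y|^{-3}.
$$
As $S(\sigma)\varphi$ is bounded in $L^2\cap L^\infty$, we get, for $N\geq1$,
\begin{equation}\label{avg}
\int\chi(v)\|V_\infty(t+\sigma)S(\sigma)\varphi_{Nv}\|_{L^2}^2\,dv\lesssim\min(1,|N\sigma|^{-3}).
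\end{equation}
By Minkowski's inequality, $\int\chi(v)I_t(\varphi_{Nv})^2dv\lesssim N^{-2}$.

On the other hand, the change of variable $y=N\sigma$ gives
$$
N\int\chi(v)B_t(\varphi_{Nv})\,dv=\int_\R\Big(\iint\chi(v)\,V_\infty\big(t+\tfrac yN,x+yv\big)\,\big|S\big(\tfrac yN\big)\varphi\big|^2(x)\,dx\,dv\Big)dy .
$$
By \eqref{avg}, the expression in parentheses is $O(\min(1,|y|^{-3/2}))$. For fixed $y$, it converges as $N\to\infty$, because $V_\infty(t+\sigma)$ and $|S(\sigma)\varphi|^2$ are continuous in $\sigma$ with values in $L^2$. Moreover, $\int_\R|y|^{-3}\chi(z/y)\,dy=c|z|^{-2}$ with $c>0$. By dominated convergence,
$$
\lim_{N\to\infty}N\int\chi(v)B_t(\varphi_{Nv})\,dv=c\int|\varphi|^2\,\big(|x|^{-2}*V_\infty(t)\big)\,dx .
$$
We apply Lemma \ref{lem-born} to $\varphi_{Nv}$, integrate against $N\chi(v)\,dv$, and let $N\to\infty$. This yields
$$
\int|\varphi|^2\,\big(|x|^{-2}*(V_\infty(t)-V_\infty(0))\big)\,dx=0 .
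$$
The function $\varphi$ is arbitrary, and convolution with $|x|^{-2}$ is injective from $L^2$ to $L^6$. Hence $V_\infty(t)=V_\infty(0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-relax}]
Let $W=V_\infty$, $H=H_0+W$ and $\gamma_\infty(t)=\gamma_f+Q_\infty(t)$. By \eqref{strong}, we can pass to the limit in the equation. For $\varphi,\psi\in C_c^\infty$, we get
$$
i\partial_t\an{\varphi,\gamma_\infty\psi}=\an{H\varphi,\gamma_\infty\psi}-\an{\varphi,\gamma_\infty H\psi}.
$$
Let $Q_*$ be a weak limit point in $\mH$ of $T^{-1}\int_0^TQ_\infty(t)\,dt$ as $T\to\infty$, and let $\gamma_*=\gamma_f+Q_*$. Averaging the last identity gives $\an{H\varphi,\gamma_*\psi}=\an{\varphi,\gamma_*H\psi}$. As $C_c^\infty$ is a core, $\gamma_*$ commutes with $H$. The properties $w*\rho(Q_*)=W$, $\|Q_*\|_\mH\leq\Lambda$ and $0\leq\gamma_*\leq\|\gamma_0\|$ are inherited through averages and weak limits.
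\end{proof}

\section{Non-existence of inhomogeneous equilibria}\label{sec-nonex}

In this section, we assume that $w\geq0$ and $\hat w\geq0$.

\begin{proposition}\label{prop-nonex}
Let $\gamma$ be an equilibrium with potential $W$. Assume condition (i) of Theorem \ref{th1}, or condition (ii) with $\gamma$ in place of $\gamma_0$. Then $W=0$.
\end{proposition}

We rely on two results. The first is due to Koch and Tataru \cite{KoT}: if $W\in L^2(\R^3)$ is real, then $H_0+W$ has no positive eigenvalue. The second is the Lieb--Thirring inequality, with the constant of \cite{FHJN}: for every finite family $(u_j)$ in $H^1(\R^3)$ which is orthonormal in $L^2$,
\begin{equation}\label{LT}
\sum_j\|\nabla u_j\|_{L^2}^2\geq K\int\Big(\sum_j|u_j|^2\Big)^{5/3}dx,\qquad K=\frac35\Big(\frac{6\pi^2}{1.456}\Big)^{2/3}.
\end{equation}
We note that $K^3>357$.

\subsection{Structure of equilibria}

\begin{lemma}\label{lem-calc}
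Let $F$ be a real Schwartz function on $\R$, and let $\Gamma(W)=F(H_0+W)-F(H_0)$ for real $W\in L^2$. The map $W\mapsto D^2\Gamma(W)D^2$ is Lipschitz from bounded subsets of $L^2$ to $\HS$. If $F$ is non-increasing on $[\inf\operatorname{spec}(H_0+W),\infty)$, then $\int W\rho(\Gamma(W))\,dx\leq0$.
\end{lemma}

\begin{proof}
Let $W_1,W_2$ lie in a bounded set, and let $R_i=(H_0+W_i+c)^{-1}$ with $c$ large. Then $0\leq R_i\leq1$ and $D^2R_i$ is bounded. The resolvent identity gives $\|D^2(R_1-R_2)\|_\HS\lesssim\|W_1-W_2\|_{L^2}$. We write $F(H_0+W_i)=R_iF_1(R_i)R_i$, where $F_1(x)=x^{-2}F(1/x-c)$ is Lipschitz on $[0,1]$. For self-adjoint operators, $\|F_1(R_1)-F_1(R_2)\|_\HS\leq\operatorname{Lip}(F_1)\|R_1-R_2\|_\HS$, see \cite{BS}. The first claim follows by changing the three factors one at a time.

Let $H=H_0+W$ and $h=e^{\nu\Delta}$. Let $\mathsf L$ and $\mathsf R$ be the commuting self-adjoint operators on $\HS$ given by multiplication by $H$ on the left and by $H_0$ on the right. Duhamel's formula reads
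$$
(e^{-itH}-e^{-itH_0})h=-i\int_0^te^{-i(t-s)\mathsf L-is\mathsf R}(Wh)\,ds .
$$
By Fourier inversion, $\Gamma(W)h=F^{[1]}(\mathsf L,\mathsf R)(Wh)$, where $F^{[1]}(E,E')=(F(E)-F(E'))/(E-E')$. This function is non-positive on the joint spectrum. Hence $\int W\rho(\Gamma(W)h^2)=\an{Wh,\Gamma(W)h}_\HS\leq0$, and we let $\nu\to0$.
\end{proof}

We write $W_-=\max(-W,0)$.

\begin{lemma}\label{lem-struct}
Let $\gamma$ be an equilibrium with potential $W$, and let $H=H_0+W$. Then $\gamma=f(H)$ on the range of $1_{H>0}$, and $W\geq-\lambda m$. If $W\neq0$, then
\begin{equation}\label{deep}
\lambda^2f(0)^2\|W_-\|_{L^\infty}\geq K^3 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\gamma\geq0$, we have $n\geq-m$, and so $W\geq-\lambda m$. Let $\epsilon>0$. We extend $f$ to a Schwartz function $F$ which is non-increasing and at most $f(0)+\epsilon$ on $[\inf\operatorname{spec}H,\infty)$.

By Lemma \ref{lem-calc}, the operator $\gamma-F(H)=Q-\Gamma(W)$ is in $\mH$. It is self-adjoint and commutes with $H$. Its eigenspaces for non-zero eigenvalues are finite dimensional, so they are spanned by eigenfunctions of $H$. Therefore
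$$
\gamma=F(H)+\sum_j\kappa_j|u_j\rangle\langle u_j|,\qquad Hu_j=E_ju_j,
$$
with $(u_j)$ orthonormal. By the theorem of Koch and Tataru, $E_j\leq0$, which gives the first claim. The series converges in $\mH$, because $D1_{H\leq0}$ is bounded. As $\gamma\geq0$, we have $\kappa_j\geq-f(0)-\epsilon$.

Let $\beta_j=-\an{u_j,Wu_j}=\|\nabla u_j\|_{L^2}^2-E_j\geq\|\nabla u_j\|_{L^2}^2$. For any finite set of indices, H\"older's inequality and \eqref{LT} give
$$
\sum\beta_j\leq\|W_-\|_{L^{5/2}}\Big(K^{-1}\sum\beta_j\Big)^{3/5}.
$$
Hence $\sum_j\beta_j\leq K^{-3/2}\int W_-^{5/2}$. Since $0\leq\hat w\leq\lambda$, we have $\|W\|_{L^2}^2\leq\lambda\int Wn$. By Lemma \ref{lem-calc},
$$
\int Wn=\int W\rho(\Gamma(W))-\sum_j\kappa_j\beta_j\leq(f(0)+\epsilon)K^{-3/2}\|W_-\|_{L^\infty}^{1/2}\|W\|_{L^2}^2 .
$$
Letting $\epsilon\to0$ gives \eqref{deep}.
\end{proof}

\subsection{Interactions with a large range}

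When $W$ varies slowly, the particles of positive energy are denser where $W<0$, which is incompatible with repulsion. A related fact is known for classical plasmas in dimension $3$, see \cite{NB}.

\begin{lemma}\label{lem-kac}
Let $f\leq1$, and let $w_1\geq0$ satisfy $\hat w_1\geq0$ and $(1+|x|^2)w_1\in L^1$. Let $\ell_k\to\infty$, and let $\gamma_k\leq1$ be an equilibrium for the interaction $\ell_k^{-3}w_1(\cdot/\ell_k)$, with potential $W_k$. Then $\|(W_k)_-\|_{L^\infty}\to0$.
\end{lemma}

\begin{proof}
Set $F_-=f\,1_{(0,\infty)}$, $F_+=F_-+1_{(-\infty,0]}$, $H_k=H_0+W_k$ and $n_k=\rho_{\gamma_k}-m$. By Lemma \ref{lem-struct}, $F_-(H_k)\leq\gamma_k\leq F_+(H_k)$. For real $\chi\in C_c^\infty$ with $\int\chi^2=1$, this gives
\begin{equation}\label{sandwich}
\Tr\chi F_-(H_k)\chi\leq m+\int\chi^2n_k\leq\Tr\chi F_+(H_k)\chi ,
\end{equation}
as one sees by multiplying on both sides by $e^{\nu\Delta}$ and letting $\nu\to0$. We have $F_+(E)\leq e^{-bE}$ and $W_k\geq-\lambda m$. By Trotter's formula, the kernel of $e^{-bH_k/2}$ is at most $e^{b\lambda m/2}$ times that of $e^{-bH_0/2}$. So the right-hand side of \eqref{sandwich} is bounded independently of $\chi$ and $k$. Hence $n_k$ and $W_k$ are bounded in $L^\infty$.

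Let $(x_k)$ be any sequence of points. It is enough to show that $W_k(x_k)\to0$ along a subsequence. We may assume that $n_k(x_k+\ell_k\,\cdot)$ converges weakly-$*$ in $L^\infty$ to some $\tilde n$. Then $W_k(x_k+\ell_k\,\cdot)$ converges locally uniformly to the continuous function $\tilde W=w_1*\tilde n$.

\emph{Step 1: the semiclassical limit.} Fix $y\in\R^3$ and let $v=\tilde W(y)$. The potentials $W_k'=W_k(x_k+\ell_ky+\cdot)$ are bounded and converge locally uniformly to $v$. So $H_k'=H_0+W_k'$ converges to $H_0+v$ in the strong resolvent sense. For $c$ large,
$$
(H_k'+c)^{-1}\chi=\big(1-(H_k'+c)^{-1}W_k'\big)(H_0+c)^{-1}\chi
$$
converges in $\HS$. The operators $(H_k'+c)^2F_\pm(H_k')$ converge strongly, because $F_\pm$ is continuous away from $0$ and $H_0+v$ has no eigenvalue. Therefore
$$
\Tr\chi F_\pm(H_k')\chi-m\to N_\pm(v),\qquad N_\pm(v)=\frac1{4\pi^2}\int_v^\infty F_\pm(E)\sqrt{E-v}\,dE-m .
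$$
The functions $y\mapsto\int\chi^2(x)\,n_k(x_k+\ell_ky+x)\,dx$ also converge weakly-$*$ to $\tilde n$. By \eqref{sandwich} and dominated convergence,
$$
N_-(\tilde W)\leq\tilde n\leq N_+(\tilde W)\quad\text{almost everywhere.}
$$
We have $N_+(v)=N_-(v)+v_-^{3/2}/(6\pi^2)$ and $N_-(0)=0$. The derivative
$$
N_-'(v)=-\frac1{8\pi^2}\int_{\max(0,v)}^\infty\frac{f(E)}{\sqrt{E-v}}\,dE
$$
is continuous and negative. As $\tilde W$ is bounded, there exist $c_0,C>0$ such that
\begin{equation}\label{sign}
\tilde W\tilde n\leq-c_0\tilde W^2,\qquad|\tilde n|\leq C|\tilde W| .
\end{equation}

\emph{Step 2: the limit vanishes.} Let $\zeta(y)=\an{\epsilon y}^{-2}\in L^2$, with $0<\epsilon<1$. We have $|\zeta(y)-\zeta(y')|\lesssim\epsilon\an{y-y'}^2\zeta(y')$, and so
$$
\|w_1*(\zeta\tilde n)-\zeta\tilde W\|_{L^2}\lesssim\epsilon\|\zeta\tilde n\|_{L^2}.
$$
Using $\hat w_1\geq0$ and \eqref{sign}, we obtain
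$$
0\leq\int\zeta\tilde n\;w_1*(\zeta\tilde n)\,dy\leq(-c_0+C'\epsilon)\|\zeta\tilde W\|_{L^2}^2 .
$$
For $\epsilon$ small, this forces $\tilde W=0$. In particular, $W_k(x_k)\to\tilde W(0)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-nonex}]
Under (i), we have $\lambda^2f(0)^2\|W_-\|_{L^\infty}\leq\lambda^3mf(0)^2<K^3$. Under (ii), Lemma \ref{lem-kac} provides $\ell_0(f,w_1)$ such that $\lambda^2f(0)^2\|W_-\|_{L^\infty}<K^3$ for all $\ell\geq\ell_0$ and all equilibria $\gamma\leq1$. In both cases \eqref{deep} fails, so $W=0$.
\end{proof}

\section{Resolution into equilibria and scattering}\label{sec-res}

In this section, we combine the previous results, and we show that the second case of Theorem \ref{th2} can occur.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{th2}]
If $\hat w\geq0$, the assumptions hold by Proposition \ref{prop-gwp} and Lemma \ref{lem-penrose}. Let $\varepsilon=\varepsilon(\Lambda)$ be given by Proposition \ref{prop-crit}, and let $t_k\to\infty$.

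We call $J\geq0$ admissible if, along some subsequence, there are points $x_k^1,\dots,x_k^J$, whose mutual distances tend to infinity, such that $V(t_k,\cdot+x_k^j)\rightharpoonup W^j\neq0$ for each $j$. By Proposition \ref{prop-relax} and Proposition \ref{prop-crit}(2), $W^j\in\mW$ and $\|W^j\|_{L^{5/2}}>\varepsilon$. Weak lower semicontinuity on large disjoint balls gives
$$
J\varepsilon^{5/2}\leq\sup_t\|V(t)\|_{L^{5/2}}^{5/2}\lesssim\Lambda^{5/2}.
$$
We take the largest admissible $J$, and a subsequence along which the conclusion of Proposition \ref{prop-relax} holds for each $j$.

Fix $t$, and let $r_k=V(t_k+t)-\sum_jW^j(\cdot-x_k^j)$. We claim that $r_k(\cdot+y_k)\rightharpoonup0$ for every sequence $(y_k)$. Up to subsequences, there are two cases. If $y_k-x_k^j$ converges for some $j$, the claim follows from the convergence to $W^j$. Otherwise, $|y_k-x_k^j|\to\infty$ for all $j$. The limit given by Proposition \ref{prop-relax} along $(t_k,y_k)$ then vanishes, by maximality of $J$, and the claim follows again.

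Consequently, $\|e^{\nu\Delta}r_k\|_{L^\infty}\to0$ for every $\nu>0$. For $2<p<3$, there is $\alpha>0$ such that
$$
\|r_k\|_{L^p}\leq\|e^{\nu\Delta}r_k\|_{L^\infty}^{1-2/p}\|r_k\|_{L^2}^{2/p}+C\nu^\alpha\|r_k\|_{H^{1/2}} .
$$
This proves \eqref{resolution}, possibly with $J=0$.

In particular, every limit point of $\|V(t)\|_{L^{5/2}}$ as $t\to\infty$ lies in $\{0\}\cup(\varepsilon,\infty)$. This function is bounded and continuous, so its limit points form an interval. If the interval is $\{0\}$, the solution scatters by Proposition \ref{prop-crit}(1). Otherwise, $J\geq1$ for every sequence, which is (b).

Finally, if $\Lambda\leq1$ is small enough, then $\|V(t)\|_{L^{5/2}}\leq\varepsilon(1)$ for all $t$, and the solution scatters. By Proposition \ref{prop-gwp}, this is the case when $\hat w\geq0$ and $\|Z_0\|_\mE$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The solution is global and Theorem \ref{th2} applies. In case (b), Proposition \ref{prop-relax} would give an equilibrium $\gamma_*$ with a non-zero potential and $\|\gamma_*\|\leq\|\gamma_0\|$. This contradicts Proposition \ref{prop-nonex}. Hence the solution scatters at $+\infty$. The equation is invariant under time reversal combined with complex conjugation of the kernels, which gives scattering at $-\infty$.
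\end{proof}

\subsection{Equilibria in the focusing case}

\begin{proposition}\label{prop-foc}
Let $w=-\delta$, and replace $f$ by $\epsilon f$ with $\epsilon>0$ small. Then \eqref{penrose} holds, and there is a stationary solution in $\Sigma_{\epsilon f}$ with a non-zero potential.
\end{proposition}

\begin{proof}
The condition \eqref{penrose} follows from Lemma \ref{lem-penrose}. Let $F_0$ be a real Schwartz extension of $\sqrt f$, and let $\Gamma$ be as in Lemma \ref{lem-calc} with $F=F_0^2$. Let $u_0$ be the positive radial $H^1$ solution of $-\Delta u_0+u_0=u_0^3$. The operator $L_0=-\Delta+1-3u_0^2$ is an isomorphism from radial $H^2$ to radial $L^2$, see \cite{CGNT}. We look for real radial $(v,\varrho)\in H^2\times L^2$ such that
$$
v=L_0^{-1}\big(3u_0v^2+v^3+\varrho(u_0+v)\big),\qquad\varrho=\epsilon\,\rho\big(\Gamma(-(u_0+v)^2-\varrho)\big).
$$
We use the norm $\|v\|_{H^2}+C\|\varrho\|_{L^2}$ with $C$ large. By Lemma \ref{lem-calc}, the right-hand sides define a contraction on a small ball when $\epsilon$ is small.

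At the fixed point, set $u=u_0+v$, $W=-u^2-\varrho$ and $H=H_0+W$. Then $W\neq0$ and $Hu=-u$. By \eqref{trace} and Lemma \ref{lem-calc}, $W\in H^2$. The operator $\gamma=\epsilon F(H)+|u\rangle\langle u|$ commutes with $H$ and has potential $W$. It equals $(\sqrt\epsilon F_0(H)+c|u\rangle\langle u|)^2$ for a suitable real $c$, so it lies in $\Sigma_{\epsilon f}$ by Lemma \ref{lem-calc} applied to $F_0$. By uniqueness in Proposition \ref{prop-lwp}, the solution with this datum is stationary.
\end{proof}

\section{Incidence at the level of random fields}\label{sec-rf}

In this section, we return to \eqref{eqonrv}. A random field $X$ is the kernel of an operator from $L^2(\Omega)$ to $L^2(\R^3)$, and its covariance is $XX^*$. Gaussian fields are complex, centred and circular. The Gaussian field with covariance $\gamma_f$ is $Y_0=g\mathcal J^*$, where $\mathcal J:L^2(\R^3)\to L^2(\Omega)$ is the isometry given by a white noise. As in \cite{dS}, we compare the laws of two fields with the Wasserstein distance $d_2$, which is the infimum of $\|X_1-X_2\|_{L^2(\Omega,H^1)}$ over all couplings.

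\begin{corollary}[of Theorem \ref{th1}]
Assume that $mf(0)^2\leq350$. Let $X$ be the solution of \eqref{eqonrv} with initial datum $X_0=Y_0+Z_0$, where $Z_0$ is any element of $L^2(\Omega,H^1(\R^3))$. Then the covariance of $X$ scatters in both time directions. In particular,
$$
\E(|X|^2)-m\in L^2(\R,\dot H^{1/2}\cap\dot H^1).
$$
If $X_0$ is Gaussian, there exist Gaussian fields $X_\pm\in Y_0+L^2(\Omega,H^1)$ such that
$$
\lim_{t\to\pm\infty}d_2\big(X(t),e^{it\Delta}X_\pm\big)=0 .
$$
\end{corollary}

\begin{proof}
We first check that $X_0X_0^*\in\Sigma_f$. Let $\mathfrak K$ be the separable closed subspace of $L^2(\Omega)$ spanned by the ranges of $\mathcal J$ and $Z_0^*$. As the symbol of $Dg$ vanishes at infinity, there is an orthogonal projection $\Pi$ of infinite rank with $Dg\Pi\in\HS$. We choose a unitary map $O:L^2(\R^3)\to\mathfrak K$ which agrees with $\mathcal J$ on the range of $1-\Pi$. Then $(1-\Pi)\mathcal J^*O=1-\Pi$, so
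$$
X_0O-g=g\Pi(\mathcal J^*O-1)+Z_0O\in\mE .
$$
Hence $\gamma_0=X_0X_0^*=(X_0O)(X_0O)^*\in\Sigma_f$.

Let $\gamma$ be the solution of \eqref{eqonop} with $w=\delta$ and datum $\gamma_0$. Then $X(t)=e^{-itm}U(t)X_0$ has covariance $\gamma(t)$, and Theorem \ref{th1} applies with $\lambda=1$.

If $X_0$ is Gaussian, so is $X(t)$, and it has the same law as $(g+Z^\sharp(t))\mathcal J^*$. Set $X_\pm=(g+Z_\pm)\mathcal J^*$. Then $S(t)X_\pm$ has the same law as $(g+S(t)_\star Z_\pm)\mathcal J^*$, because both fields are Gaussian with the same covariance. Therefore
$$
d_2\big(X(t),S(t)X_\pm\big)\leq\|Z^\sharp(t)-S(t)_\star Z_\pm\|_\mE ,
$$
which tends to $0$.
\end{proof}

\end{document}
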